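# Optimal packings of perfect matchings in random hypergraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix $k\ge3$ and let $k\mid n$. We prove that, with high probability, every hypergraph $H$ in the random $k$-uniform hypergraph process on $n$ vertices contains $\delta(H)$ edge-disjoint perfect matchings. This determines the maximum number of edge-disjoint perfect matchings in $H^k_{n,p}$ exactly, for every $p$.

## 1. Introduction

Throughout, $k\ge 3$ is fixed, a *$k$-graph* is a $k$-uniform hypergraph, and $N=\binom{n-1}{k-1}$. A $k$-graph $H$ has at most $\delta(H)$ edge-disjoint perfect matchings, where $\delta(H)$ is its minimum vertex degree.

**Previous results.** Assume $k\mid n$.

* Johansson, Kahn and Vu [7] showed that the threshold for one perfect matching in $H^k_{n,p}$ has order $\log n/N$. Kahn [8, 9] found the sharp threshold and proved that, with high probability (whp), a perfect matching appears when the last isolated vertex disappears. Frieze and Pérez-Giménez obtained any fixed number of perfect matchings at $p=(1+\varepsilon)\log n/N$; see [6, Section 1].
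* Improving on Frieze and Krivelevich [5], Ferber and Vu [3] found $(1-o(1))Np$ edge-disjoint perfect matchings when $Np\ge\log^{C(k)}n$. They conjectured that $Np/\log n\to\infty$ suffices.
* For $k=3$ and $n^{-2/3-1/200}\le p\le0.99$, Chatterjee, Ferber, Sales and Shurman [1] cover all but a sparse remainder by disjoint perfect matchings. They deduce that the chromatic index equals the maximum degree.
* Cheng, Glock and Lane [2] decompose regular $k$-graphs of minimum $(k-1)$-degree at least $(1/2+\varepsilon)n$ into perfect matchings.

We show that the trivial upper bound is attained at all densities simultaneously. The *random $k$-graph process* adds the $k$-subsets of $[n]$ one at a time in uniformly random order.

**Theorem 1.** *Fix $k\ge3$ and let $n\to\infty$ with $k\mid n$. Whp every $k$-graph $H$ in the random $k$-graph process contains $\delta(H)$ edge-disjoint perfect matchings.*

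In particular, for every $p=p(n)\in[0,1]$, whp the maximum number of edge-disjoint perfect matchings in $H^k_{n,p}$ is exactly $\delta(H^k_{n,p})$. This is at least $Np-O(\sqrt{Np\log n})$, which proves the Ferber–Vu conjecture. Also, whp, for all $r$ at once, the hitting time for $r$ disjoint perfect matchings equals the hitting time for minimum degree $r$. The case $r=1$ is Kahn's theorem, which we do not use.

**Method.** The main step is Proposition 5. We count partial packings whose last matching has uncovered vertices, and show that covering $k$ more vertices rarely reduces the count by much. The earlier matchings are counted rather than fixed, so no randomness is spent on them. Comparing counts of matchings that avoid different sets, using entropy and the deletion of random edges, is an idea from [7, 8].

At higher densities we expose edges in rounds and cover the leftover of each round in the next one. This follows Knox, Kühn and Osthus [10] and is also used in [1]. As in [9], vertices of low degree are covered separately. The result of [2] is needed only when $\delta(H)>(1-\frac1{20k})N$.

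## 2. Preliminaries

We identify a $k$-graph with its edge set. We write $\Delta$ for maximum degree and $\Delta_2$ for the maximum number of edges containing a pair of vertices. A *packing for the targets* $V_1,\dots,V_r$ consists of edge-disjoint matchings $M_1,\dots,M_r$ with $V(M_i)=V_i$. "W.o.p." means with probability $1-n^{-\omega(1)}$.

Give the $k$-sets independent uniform labels in $[0,N]$, and let $H_d$ consist of those with label at most $d$. This realises the process, and $H_d$ is distributed as $H^k_{n,d/N}$.

We use Harris's inequality and the Chernoff bounds
$$\mathbb P(X\le\mu-t)\le e^{-t^2/2\mu},\qquad \mathbb P(X\ge\mu+t)\le e^{-t^2/(2\mu+t)},\qquad \mathbb P(X\ge t)\le(e\mu/t)^t$$
for a sum $X$ of independent indicators with mean $\mu$. The first also holds for hypergeometric $X$.

If edges are independent and each event $A_v$ depends only on the edges at $v$, Finner's inequality [4] gives
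$$\mathbb P\Big(\bigcap_{v\in Y}A_v\Big)\le\prod_{v\in Y}\mathbb P(A_v)^{1/k}.\tag{1}$$
A union bound over $Y$ then shows that, for fixed $0<c\le1$,
$$\text{if all }\mathbb P(A_v)\le n^{-c},\text{ then w.o.p. at most }n^{1-c/(2k)}\text{ of the }A_v\text{ occur.}\tag{2}$$

We also use the following consequences of known theorems.

**Theorem A** (Molloy and Reed [12]). *For fixed $c>0$ and large $D$, a $k$-graph with $\Delta\le D$ and $\Delta_2\le D^{1-c}$ has list chromatic index at most $D+D^{1-c/(2k)}$.*

**Theorem B** (Cheng, Glock and Lane [2]). *Let $n$ be large and divisible by $k$. A vertex-regular $k$-graph on $n$ vertices in which every $(k-1)$-set lies in at least $0.6n$ edges decomposes into perfect matchings.*

**Lemma 2.** *There is $c_0=c_0(k)\in(0,\frac1{10})$ such that:*

*(a) if $0.6\log n\le d\le(1-\frac1{30k})N$, then w.o.p. $\delta(H_d)<d-c_0\sqrt{d\log n}$;*

*(b) if $\frac12\le d\le N/2$, then w.o.p. $\Delta(H_d)\ge d+\sqrt d$.*

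*Proof.* Put $s=\sqrt{d\log n}$ and fix a set $Y$ of $\lceil\sqrt n\rceil$ vertices. Write the degree of $v\in Y$ as $X_v+X_v'$, where $X_v$ counts the edges meeting $Y$ only in $v$. The $X_v$ are independent binomials with mean $\mu\sim d$, and $\mathbb EX_v'=O(d/\sqrt n)$. By Chernoff, w.o.p. all $X'_v\le\mathbb EX_v'+c_0s$ in (a), and all $X_v'\ge\mathbb EX'_v-\sqrt d$ in (b).

Stirling's formula gives $\mathbb P(X_v=x)=\Omega\big(x^{-1/2}e^{-30k(x-\mu)^2/\mu}\big)$ for possible values $x\ge1$. Summing over $\lceil\sqrt d\rceil$ consecutive values gives $\mathbb P(X_v\le\mu-3c_0s)\ge n^{-1/4}$ in (a) if $c_0$ is small, and $\mathbb P(X_v\ge\mu+2\sqrt d)=\Omega(1)$ in (b). W.o.p. some $v\in Y$ has such a deviation. ∎

Call a $k$-graph $\Gamma$ *$h$-flexible* if, whenever $kh$ pairwise disjoint $(k-1)$-sets of vertices are divided into $k$ groups of size $h$, one can choose a set from each group so that their union has a perfect matching in $\Gamma$. Flexibility is preserved by adding edges and by taking induced subgraphs.

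**Lemma 3.** *If $p^h=n^{-\omega(1)}$, then w.o.p. the complement of $H^k_{n,p}$ is $h$-flexible.*

*Proof.* Fix the groups. A set $\{y_1,\dots,y_{k-1}\}$ of the last group can be used if, for each $t<k$, some $f$ in group $t$ makes $f\cup\{y_t\}$ a non-edge. This fails with probability at most $kp^h$, independently for the $h$ sets of the last group. The union bound is $(n^{k^2}kp^h)^h$. ∎

## 3. Counting almost perfect matchings

Put $\Lambda(g)=(g/e^{k-1})^{n/k}$. The next lemma uses the entropy method as in Luria [11], and Rödl's nibble [13]. We include a proof because we need polynomially small errors with no lower bound on $g$ in terms of $n$.

**Lemma 4.** *For each $c\in(0,1)$ there is $b>0$ such that the following holds for large $g$. Let $G$ be a $k$-graph on $n$ vertices with $\Delta_2(G)\le g^{1-c}$.*

*(a) If $|G|\le gn/k$ and $g^{-c/k}\le\alpha\le\frac12$, then at most $\Lambda(g)\exp(O(\alpha\log(1/\alpha)n))$ matchings of $G$ miss at most $\alpha n$ vertices.*

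*(b) If $\sum_v|d_G(v)-g|\le g^{1-c}n$, then at least $\Lambda(g)\exp(-g^{-b}n)$ matchings of $G$ miss at most $g^{-b}n$ vertices.*

*Proof.* (a) There are $\exp(O(\alpha\log(1/\alpha)n))$ choices for the covered set. Fix one, of size $n'$, and let $M$ be uniform among its $\Phi\ge1$ perfect matchings. Give the vertices independent uniform priorities in $[0,1]$, and reveal their $M$-edges in decreasing order of priority.

A vertex $v$ of priority $z$ contributes entropy only if it is first in its $M$-edge, which has probability $z^{k-1}$. Given this, an edge at $v$ meeting $k$ different edges of $M$ is still available with probability $z^{k(k-1)}$. On average over $v$, at most $k^2\Delta_2(G)$ edges at $v$ meet some edge of $M$ twice. Jensen's inequality and the substitution $y=z^k$ give
$$\log\Phi\le\frac{n'}k\int_0^1\log\Big(\frac{gn}{n'}y^{k-1}+k^2g^{1-c}\Big)dy\le\log\Lambda(g)+O\big((\alpha+g^{-c/k})n\big),$$
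where we used $\log(1+x)\le kx^{1/k}$.

(b) Put $\kappa=g^{-c/2}$, $\xi=g^{-c/(20k)}$ and $u=1-\xi$. Let $T$ be minimal with $u^T\le\xi$, and for $t\le T$ put
$$n_t=u^tn,\qquad g_t=u^{(k-1)t}g,\qquad \mu_t=\xi n_t/k,\qquad \delta_t=(t+1)\kappa^{1/3}=o(\xi).$$
The hypotheses force $n\ge g^c/2$. Hence $n_t,g_t\ge1/\kappa$ and $\Delta_2(G)\le\kappa g_t$.

A *$t$-state* is a subgraph of $G$ with maximum degree at most $g_t$, at most $(1+\delta_t)n_t$ vertices, and at least $(1-\delta_t)g_tn_t/k$ edges. Deleting excess edges from $G$ gives a $0$-state.

In a $t$-state $G'$, select a set $X$ of edges independently with probability $x=\xi/g_t$ and delete their vertices. Each vertex survives with probability at least $u$. Delete further vertices independently to make this probability exactly $u$. Then any $l\le2k$ vertices all survive with probability $(1+O(\kappa))u^l$.

Consequently, the numbers of surviving vertices and edges have standard deviations $O(\sqrt\kappa n_t)$ and $O(\sqrt\kappa g_tn_t)$. The number of edges at a vertex whose other vertices survive has mean at most $(1+O(\kappa))g_{t+1}$ and standard deviation $O(\sqrt\kappa g_t)$. So reducing the maximum degree to at most $g_{t+1}$ costs $O(\sqrt\kappa g_tn_t)$ edges in expectation. With probability $1-o(1)$, the surviving vertices therefore carry a $(t+1)$-state.

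The expected number of intersecting pairs in $X$ is $O(\xi\mu_t)$. Thus, for a suitable constant $C$, with probability at least $1/2$ we obtain a $(t+1)$-state, $|X|=(1\pm\xi)\mu_t$, and $X$ contains a matching of size $m_t=\lfloor(1-C\xi)\mu_t\rfloor$. Each such $X$ has probability
$$x^{|X|}(1-x)^{|G'|-|X|}=\exp\big(-\mu_t\log(eg_t/\xi)+O(\xi\mu_t\log g)\big),$$
and each matching of size $m_t$ lies in at most $\exp(O(\xi\mu_t\log g))$ such sets. Hence at least $\exp(\mu_t\log(eg_t/\xi)-O(\xi\mu_t\log g))$ matchings of size $m_t$ in $G'$ are vertex-disjoint from a $(t+1)$-state in $G'$.

Iterate for $t<T$. The resulting matchings miss $O(\xi n)$ vertices. Since $\sum_t\xi u^t\le1$, the multinomial theorem shows that each arises at most $\prod_t(\xi u^t)^{-\mu_t}$ times. The logarithm of their number is therefore at least
$$\frac nk\sum_{t<T}\xi u^t(1+\log g+kt\log u)-O(\xi n\log g)\ge\log\Lambda(g)-O(\xi n\log g).$$
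Here we used $\sum_{t<T}\xi u^t\ge1-\xi$ and $\sum_{t\ge0}t\xi u^t\log(1/u)\le1$. Take $b=c/(40k)$. ∎

## 4. Packing when every vertex has spare edges

**Proposition 5.** *For each $0<c\le\frac1{4k}$ there is $\gamma\in(0,c)$ such that the following holds for every fixed $C$ and large $n$. Let $|V|=n$ and $\frac12\log n\le D\le n^{k-3/2}$, and put*
$$\beta=D^{-c},\qquad \ell=D^{1-\gamma}+\log n/\sqrt{\log\log n}.$$
*Let $\Gamma$ be an $h$-flexible $k$-graph on $V$, with $h\le\log^3D$. Let $H$ contain each $e\in\Gamma$ independently with probability $p_e$, where*
$$C^{-1}\le p_en^{k-1}/D\le C,\qquad \textstyle\sum_ep_e\le(1+\beta)nD/k.$$
*Fix reals $t_v$ with $\mathbb P(d_H(v)\ge t_v)\ge\frac12$, and let $\mathcal L$ be the event that $d_H(v)\ge t_v$ for all $v$. Fix targets $V_1,\dots,V_r\subseteq V$ with $k\mid|V_i|$ and $|V\setminus V_i|\le\beta n$.*

*Call $v$* safe *if $d_H(v)\ge t_v+\ell$. Call $H$* tame *if*

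* *(T1) $\Delta(H)\le CD$, $\Delta_2(H)\le\beta D$ and $\sum_v|d_H(v)-D|\le\beta nD$;*
* *(T2) at most $\beta n$ vertices are unsafe;*
* *(T3) for all $i$ and $x\in V_i$, at least $r+\ell$ edges of $H[V_i]$ consist of $x$ and $k-1$ safe vertices.*

*Then $\mathbb P(H\text{ is tame and has no packing for }V_1,\dots,V_r\mid\mathcal L)\le D^{-10}$.*

The proof occupies the rest of this section.

### 4.1 The counts

Put
$$\varepsilon=D^{-\gamma},\qquad\theta=\varepsilon^{k+4},\qquad\eta=\theta^2,\qquad\zeta=\eta^2,\qquad\alpha=\zeta^2.$$
Let $b$ be given by Lemma 4 for $c/2$, and choose $\gamma$ so small that $\alpha\ge\max(\beta^{1/(10k)},D^{-b/2})$. In particular $\alpha\ge n^{-1/100}$.

Suppose $H$ is tame. Then $m:=|H|=(1\pm\beta)nD/k$, and (T3) implies $r\le(1-\varepsilon/2)D$. Lemma 4(a) gives:

**(U)** If $G\subseteq H$, $|G|\le gn/k$ and $\alpha D\le g\le2D$, then at most $\Lambda(g)e^{\zeta n}$ matchings of $G$ miss at most $2\alpha n$ vertices of $V$.

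Let $\mathcal E_i$ be the family of subgraphs of $H$ that are unions of packings for $V_1,\dots,V_i$, with $\mathcal E_0=\{\varnothing\}$. At stage $i$, put
$$g=D-i+1\ge\varepsilon D/2,\qquad \Xi=|\mathcal E_{i-1}|\,\Lambda(g).$$
Let $\Omega_j$ be the set of pairs $(E,M)$ such that $E\in\mathcal E_{i-1}$ and $M$ is a matching in $(H\setminus E)[V_i]$ missing exactly $kj$ vertices of $V_i$. Put $W_j=|\Omega_j|$. Say that stage $i$ *succeeds* if $W_0\ge\Xi e^{-\zeta n}$. If all stages succeed, then $\mathcal E_r\neq\varnothing$.

For each $E\in\mathcal E_{i-1}$, the degrees of $(H\setminus E)[V_i]$, viewed as a $k$-graph on $V$, differ from $g$ by $O(\beta nD)$ in total. So Lemma 4(b) gives
$$W_{j_0}\ge\Xi e^{-2\alpha n}\quad\text{for some }j_0\le\alpha n/k.\tag{3}$$

Call $e\in H$ *typical* for $\mathcal F\subseteq\Omega_j$ if at least $D^{-2}|\mathcal F|$ pairs in $\mathcal F$ have $e\in M$, and at least $D^{-2}|\mathcal F|$ have $e\notin E\cup M$.

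**Claim 1.** *Suppose $H$ is tame and the stages before $i$ succeed. If $j\le\alpha n/k$, $\mathcal F\subseteq\Omega_j$ and $|\mathcal F|\ge\Xi e^{-3\zeta n}$, then all but $2\eta m$ edges of $H$ are typical for $\mathcal F$.*

*Proof.* By (U), a member of $\mathcal E_l$ arises as $E\cup M$ at stage $l$ in at most $\Lambda(\max(l,\alpha D))e^{\zeta n}$ ways. Writing $\mathsf h$ for the binary entropy in natural units, we obtain
$$\log|\mathcal E_{i-1}|\ge\frac nk\sum_{l<i}\log\frac{D-l+1}{\max(l,\alpha D)}-2\zeta nD\ge\frac{nD}k\,\mathsf h\Big(\frac{i-1}D\Big)-O(\zeta m).$$
All members of $\mathcal E_{i-1}$ have the same size $m'=(i-1)n/k+O(\beta m)$. Hence
$$|\mathcal E_{i-1}|\ge\binom m{m'}e^{-O(\zeta m)},\qquad m-m'=(1+O(\beta/\varepsilon))\frac{gn}k.\tag{4}$$

Fix $A\subseteq H$ of size $\lceil\eta m\rceil$. Call $E$ *fair* if $|A\setminus E|\ge\eta(m-m')/2$. The proportion of unfair $m'$-subsets of $H$ is $e^{-\Omega(\eta\varepsilon m)}$. By (U), each $E$ lies in at most $\Lambda(g)e^n$ pairs. Since $\zeta m+n=o(\eta\varepsilon m)$, (4) shows that only $o(|\mathcal F|)$ pairs have unfair $E$.

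If $E$ is fair, then $|H\setminus(E\cup A)|\le(1-\eta/3)gn/k$. Choosing $M\cap A$ and applying (U) to $M\setminus A$, we see that at most
$$\Xi\exp\big(2\zeta n-\eta n/(3k)\big)=o(|\mathcal F|)$$
pairs have fair $E$ and $|M\cap A|\le n/D$.

Thus almost all pairs in $\mathcal F$ satisfy both $|M\cap A|>n/D$ and $|A\setminus(E\cup M)|>n$. As $|A|D^{-2}=o(n/D)$, neither condition for typicality can fail on all of $A$. ∎

### 4.2 Covering $k$ more vertices

Fix $i$ and $1\le j\le\alpha n/k$. For $F\subseteq\Gamma$ and $Y\subseteq V_i$, let $w_F(Y)$ count the pairs $(E,M)$ such that

* $E\subseteq F$ is the union of a packing for $V_1,\dots,V_{i-1}$;
* $M$ is a matching in $(F\setminus E)[V_i\setminus Y]$ missing exactly $k(j-1)$ vertices of $V_i\setminus Y$.

Put $w_F(Y)=0$ if $Y\not\subseteq V_i$. This count is increasing in $F$. For a $k$-set $Z\subseteq V_i$, $w_H(Z)$ counts the members of $\Omega_j$ in which $M$ misses all of $Z$.

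**Claim 2.** *Fix $Z=\{x_1,\dots,x_k\}\subseteq V_i$ and an integer $1\le\sigma\le\min(\ell/2,\log n)$. Let $\mathcal X$ be the event that $H$ is tame, the stages before $i$ succeed, and*
$$w_H(Z)\ge\Xi e^{-2\zeta n},\qquad W_{j-1}<e^{-\sigma/\eta}w_H(Z).$$
*Then $\mathbb P(\mathcal X\mid\mathcal L)\le\varepsilon^\sigma$.*

*Proof.* We define sequences of edges called records. We bound their expected number, and then show that each $H\in\mathcal X\cap\mathcal L$ has many more.

Put $T=\lceil\sigma\theta^{-1}\log(1/\theta)\rceil$ and $\varphi=\varepsilon^{k+2}$. Then
$$(1-\theta)^T\le\theta^\sigma,\qquad \varphi^\sigma D^{-2kT}\ge e^{-\sigma/\eta}\ge e^{-\zeta n},\qquad \eta T=o(\sigma).\tag{5}$$

*Blocks and gadgets.* Put $q_e=p_e/(1-p_e)$ and $Q=\sum_eq_e\le(1+O(\beta))nD/k$. The *weight* of a tuple of edges is the product of their $q_e$.

A *block* is an ordered $(k-1)$-tuple of edges of $\Gamma$, so the blocks have total weight $Q^{k-1}$. The *$F$-score* of a block $\mathbf a$ is $w_F(Z\cup V(\mathbf a))$. List the blocks by increasing $F$-score, breaking ties by a fixed rule. Those in the shortest initial segment of weight at least $\theta Q^{k-1}$ are *$F$-low*, and the rest are *$F$-high*. There are $O(\theta n^{k(k-1)})$ low blocks. Let $u(F)$ be the score of the last low block. Every score is increasing in $F$, so $u(F)$ is too.

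A *gadget* is a tuple $(f_1,\dots,f_k)$ of pairwise disjoint edges of $\Gamma$ such that $x_l\in f_l$ for all $l$, and $(f_1\cup\dots\cup f_k)\setminus Z$ is the vertex set of a block. Fix one such block for each gadget, and call the gadget $F$-low if its block is. Each block serves $O(1)$ gadgets. Hence all gadgets have total weight $O(D^k)$, and the $F$-low gadgets have total weight $O(\theta D^k)$.

*Records.* Let $\mathcal L_Z$ be the family of $F\subseteq\Gamma$ with $d_F(v)\ge t_v$ for all $v\notin Z$. Harris's inequality gives $\mathbb P(\mathcal L_Z)\le2^k\mathbb P(\mathcal L)$.

Consider a sequence $S$ of $\sigma$ gadgets followed by blocks $\mathbf a_1,\dots,\mathbf a_T$, all of whose edges are distinct edges of $H$. Put $F_0=H\setminus S$ and $F_t=F_{t-1}\setminus\mathbf a_t$. The sequence is a *record* if $F_T\in\mathcal L_Z$ and
$$\text{all gadgets of }S\text{ are }F_0\text{-low,}\quad\text{or}\quad\mathbf a_t\text{ is }F_t\text{-high for every }t.\tag{6}$$
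In the product measure, the probability of $H$ equals that of $F_T$ times the weight of the sequence. Choose $F_T$ first, then $\mathbf a_T,\dots,\mathbf a_1$, and finally $S$. In this order $F_t$ is known when $\mathbf a_t$ is chosen, and $F_0$ is known when $S$ is chosen. By (5),
$$\mathbb E[\text{number of records}]\le2\,\mathbb P(\mathcal L_Z)\,Q^{(k-1)T}\big(O(\theta D^k)\big)^\sigma.\tag{7}$$

Now fix $H\in\mathcal X\cap\mathcal L$.

*Choosing gadgets.* We use only gadgets of $H$ whose vertices outside $Z$ are safe. Take a pair $(E,M)$ counted by $w_H(Z)$, and suppose that fewer than $\sigma$ gadgets have been chosen. By (T3), each $x_l$ lies in a set $U_l$ of at least $\ell/2$ edges, with all other vertices safe, that belong neither to $E\cup M$ nor to the chosen gadgets.

Sample $h$ edges independently and uniformly from each $U_l$, and remove $x_l$ from them. With probability $1-O(h^2\beta D/\ell)\ge\frac12$, the resulting $(k-1)$-sets are pairwise disjoint and avoid $Z$. In that case flexibility makes one of the $h^k$ transversals a gadget. So $U_1\times\dots\times U_k$ contains at least $\frac12(\ell/2h)^k\ge\varepsilon^{k+1}D^k$ gadgets.

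Summing over sequences $S$ of $\sigma$ edge-disjoint gadgets of this kind gives
$$\sum_Sw_{H\setminus S}(Z)\ge(\varepsilon^{k+1}D^k)^\sigma w_H(Z).$$
There are at most $(CD)^{k\sigma}$ terms, each at most $w_H(Z)$. Thus at least $(\varphi D^k)^\sigma$ sequences satisfy $w_{F_0}(Z)\ge\varphi^\sigma w_H(Z)$. Fix one.

*Choosing blocks.* We choose the blocks successively so that
$$\min\{w_{F_t}(Z),\ w_{F_t}(Z\cup V(\mathbf a_t))\}\ge\varphi^\sigma D^{-2kt}w_H(Z).\tag{8}$$
Choose the edges of $\mathbf a_t$ one at a time, keeping two subfamilies of the pairs counted by $w_{F_{t-1}}(Z)$. In the first, all edges so far chosen for $\mathbf a_t$ lie in $M$. In the second, they all lie outside $E\cup M$.

Require the next edge to be typical for both subfamilies, which in particular puts it in $F_{t-1}$. Require it also to consist of safe vertices and to be vertex-disjoint from all earlier block edges. Each choice shrinks the subfamilies by a factor of at most $D^2$, so by (5) Claim 1 always applies. The number of choices for each edge is at least
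$$m-4\eta m-O((\beta n+T)D)\ge(1-6\eta)Q.$$
The second subfamily gives the first bound in (8). Removing $\mathbf a_t$ from $M$ in the first subfamily gives the other bound.

Altogether we obtain at least $(\varphi D^k/2)^\sigma Q^{(k-1)T}$ sequences.

*These sequences are records.* Outside $Z$, only safe vertices lose edges, and each loses at most $\sigma+1\le\ell$. So $F_T\in\mathcal L_Z$.

Suppose (6) fails. Then some gadget $\mathbf f$ of $S$ is not $F_0$-low, and some $\mathbf a_t$ is $F_t$-low. Adding the edges of $\mathbf f$ to $M$ injects the pairs counted by $w_{F_0}(V(\mathbf f))$ into $\Omega_{j-1}$. Therefore
$$W_{j-1}\ge w_{F_0}(V(\mathbf f))\ge u(F_0)\ge u(F_t)\ge w_{F_t}(Z\cup V(\mathbf a_t))\ge e^{-\sigma/\eta}w_H(Z),$$
contrary to $H\in\mathcal X$.

Comparing with (7) gives $\mathbb P(\mathcal X\mid\mathcal L)\le2^{k+1}(O(\theta/\varphi))^\sigma\le\varepsilon^\sigma$. ∎

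### 4.3 Completing the proof of Proposition 5

For $1\le j\le\alpha n/k$, call the step $(i,j)$ *$\sigma$-costly* if $H$ is tame, the stages before $i$ succeed, and
$$W_j\ge\Xi e^{-\zeta n},\qquad W_{j-1}<\tfrac12(j/n)^ke^{-\sigma/\eta}W_j.$$
The ratios $w_H(Z)/W_j$ lie in $[0,1]$ and have average $\binom{kj}k/\binom{|V_i|}k\ge(j/n)^k$. So at a $\sigma$-costly step, the event of Claim 2 holds for at least a proportion $\frac12(j/n)^k$ of the sets $Z$. By Markov's inequality,
$$\mathbb P\big((i,j)\text{ is }\sigma\text{-costly}\mid\mathcal L\big)\le2(n/j)^k\varepsilon^\sigma.$$

Take $\sigma_1=\lceil(2k+20)/\gamma\rceil$ and $\sigma_2=\lceil20k\log n/\log(1/\varepsilon)\rceil=O(\log n/\log\log n)$. Both are allowed in Claim 2. There are at most $Dn$ steps. By a union bound and Markov's inequality, with conditional probability at least $1-D^{-10}$ no step is $\sigma_2$-costly, and at most $n/D^2$ steps with $j\ge n/D^2$ are $\sigma_1$-costly.

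Suppose this holds, $H$ is tame, and the stages before $i$ succeed. Start from (3) and decrease $j$. While $W_j\ge\Xi e^{-\zeta n}$, each step lowers $\log W_j$ by at most $O(1/\eta)$, except for at most $2n/D^2$ steps that lower it by at most $O(\log n/\eta)=O(D/\eta)$. The total loss is at most
$$O\big(\alpha n/\eta+n/(D\eta)\big)=o(\zeta n).$$
So the bound $W_j\ge\Xi e^{-\zeta n}$ persists down to $j=0$, and stage $i$ succeeds. Induction on $i$ completes the proof. ∎

## 5. Two covering lemmas

The first lemma covers a given hypergraph $G$ using fresh random edges.

**Lemma 6.** *There is $K=K(k)\ge1$ such that the following holds for fixed $c\in(0,1)$ and $\nu\in(0,1/K]$, and large $n$. Let $V=P_0\cup\dots\cup P_k$ be a partition of an $n$-set into parts of size at least $n/(k+2)$. Let $\log^{1+c}n\le D\le n^{k-7/4}$, $\frac1{30k}\le\rho\le1$ and $h\le2\log^2D$. Assume:*

* *In the $k$-graph $\Gamma$, every $(k-1)$-set has $\rho|P_a|\pm n^{1-c}$ neighbours in each $P_a$.*
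* *$G$ is a $k$-graph on $V$, edge-disjoint from $\Gamma$, with $\Delta(G)\le D/K$ and $\Delta_2(G)\le D^{1-c}$.*
* *The targets $V_1,\dots,V_r$ satisfy $k\mid|V_i|$ and $|V\setminus V_i|\le D^{-c}n$, and each vertex lies outside at most $D^{1-c}$ of them.*
* *The number of targets satisfies*
$$D/2\le r\le D+\delta(G)-k(\Delta(G)-\delta(G))-3\nu D.\tag{9}$$

*Let $R$ contain each edge of $\Gamma$ independently with probability $D/(\rho N)$. With probability $1-O(D^{-10})$, either $\Gamma\setminus R$ is not $h$-flexible, or $G\cup R$ has a packing for the targets that uses every edge of $G$.*

*Proof.* Take $c_1>0$ small in terms of $c$ and $k$, and put $c_2=c_1/(4k)$. Every edge misses some part, so we can partition $G=G_0\cup\dots\cup G_k$ with $G_a$ lying in $X_a=V\setminus P_a$.

*Splitting $R$.* For a union of parts $X$ and a function $y:X\to[0,D]$, give each $k$-set $e\subseteq X$ the weight $\sum_{v\in e}y(v)/\binom{|X|-2}{k-1}$. The weighted degree of $v\in X$ is then
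$$y(v)+\frac{k-1}{|X|-k}\sum_{u\in X}y(u).\tag{10}$$
Define the following weightings.

1. *Padding $a$:* take $X=X_a$ and $y(v)=D/K-d_{G_a}(v)$. The degrees on $X_a$ are $u_a-d_{G_a}(v)$, for a number $u_a\in[D/K,2kD/K]$.
2. *Waste:* take $X=V$ and $y(v)=d_G(v)-\delta(G)$. The degrees are $d_G(v)-\delta(G)+z$, where $z\le k(\Delta(G)-\delta(G))$.
3. *Connectors:* the uniform weighting on $V$ with degree $\nu D$.
4. *Inner $a$:* the uniform weighting on $P_a$ with degree $D_a=u_a+\nu D$.

For large $K$, these sum to at most $D/(2N)$ on each $k$-set. Let the *main* weighting be $D/N$ minus their sum. Its degree is the same at every vertex, namely
$$D_*=D+\delta(G)-z-\sum_au_a-2\nu D\in[D/2,D].$$

Generate $R$ as a disjoint union of pieces, one for each weighting. Independently, each $e\in\Gamma$ enters a given piece with probability equal to its weight divided by $\rho$. By the assumption on $\Gamma$, each vertex and each pair in $X$ lies in a proportion $(1+O(n^{-c}))\rho$ of its possible edges inside $X$. So expected degrees agree with the weighted degrees up to $O(Dn^{-c})$. W.o.p. all degrees in all pieces are within $D^{1-c_1}$ of the weighted degrees, and $\Delta_2(R)\le D^{1-c_1}$.

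After some pieces are revealed, any other piece still has independent edges among the remaining edges of $\Gamma$. Its probabilities change by factors $1+O(D/N)$.

*Colouring $G$.* Reveal the paddings. Regard targets as colours, where $e$ may receive colour $i$ only if $e\subseteq V_i$. Assign $\lceil u_a+D^{1-c_2}\rceil$ targets to each $a$, disjointly. This uses at most $D/4$ targets; call the others *main*.

By Theorem A, $G_a$ together with its padding has a proper colouring by the targets assigned to $a$. Each vertex of $X_a$ misses at most $2D^{1-c_2}$ of these colours. Hence at most $2D^{1-c_2/2}$ colours miss more than $D^{-c_2/2}n$ vertices of $X_a$. Erase those colour classes, and make their targets main.

The erased edges of $G$ have maximum degree $O(D^{1-c_2/2})$. Colour them greedily and properly by main targets, using each colour at most $D^{-c_2/4}n$ times. This is possible because only $o(D)$ colours are unavailable at each step.

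*Using connectors.* Consider in turn each pair $(v,a)$ with $v\in X_a$, and reveal the connectors consisting of $v$ and $k-1$ vertices of $P_a$. Since $k\ge3$, different pairs concern different $k$-sets.

Let $i$ be a colour still assigned to $a$ that misses $v$, with $v\in V_i$. Only $o(n)$ vertices of $P_a$ are outside $V_i$ or already covered in colour $i$. So w.o.p. $\Omega(D)$ of the newly revealed connectors avoid them. There are $o(D)$ such colours $i$, so we can give each a different suitable connector. At the end, every colour $i$ assigned to $a$ covers all of $V_i\cap X_a$.

*Finishing.* Remove the covered vertices from each target. The targets assigned to $a$ now lie in $P_a$ and miss $O(D^{-c_2/2}n)$ of its vertices. There are at most $D_a-\nu D/2$ of them. The main targets miss $O(D^{-c_2/4}n)$ vertices of $V$, and by (9) there are at most $D_*-\nu D/2$ of them.

Condition on the paddings and connectors, and delete their edges from $\Gamma$. If the result is not $h$-flexible, neither is $\Gamma\setminus R$. Otherwise apply Proposition 5 to each inner piece, on $P_a$ with degree $D_a$, and to the main piece with degree $D_*$. Use exponent $c_2/10$ and $t_v=-\ell$, so that all vertices are safe and $\mathcal L$ is certain.

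Condition (T1) holds w.o.p. as noted above. For each vertex of a target, the number of edges of its piece that leave the target has mean $o(D)$. Since $\ell=o(D)$, (T3) also holds w.o.p. The resulting packings complete the colour classes. ∎

The second lemma covers a set of exceptional vertices.

**Lemma 7.** *Let $J$ be a $k$-graph on $n$ vertices, all of whose edges meet a set $B$, with $d_J(b)\ge r$ for all $b\in B$. Suppose that every vertex $v$ lies in $o(r)$ edges meeting $B\setminus\{v\}$, and that $\Delta_2(J)=o(r/\log n)$. For large $n$, $J$ has $r$ edge-disjoint matchings that each cover $B$.*

*Proof.* Delete edges meeting $B$ in only one vertex until all degrees in $B$ equal $r$. It suffices to colour the remaining edges properly with $r$ colours. Order $B$, and let the *owner* of an edge be its first vertex in $B$.

Process the vertices $b\in B$ in order. There are $(1-o(1))r$ edges owned by $b$, and equally many colours missing at $b$. Join such an edge to such a colour if the colour is absent at all its vertices. Each edge is non-adjacent to $o(r)$ colours. If some colour is non-adjacent to more than $r/10$ edges, stop. Otherwise repeated use of Hall's theorem gives $\lceil r/4\rceil$ disjoint perfect matchings in this bipartite graph. Colour according to a uniformly random one.

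Fix $b$ and a colour $i$. For an edge $f\not\ni b$ with an earlier owner, let $y(f)\le k\Delta_2(J)$ count the edges owned by $b$ that meet $f$. A common vertex is never the owner of $f$, so $\sum_fy(f)=o(r^2)$.

Let $Y$ be the sum of $y(f)$ over those $f$ that receive colour $i$. Each step adds at most $k\Delta_2(J)$ to $Y$, and the conditional expected increments total at most $(4/r)\sum_fy(f)=o(r)$. Using $e^x\le1+2x$ on $[0,1]$, we get
$$\mathbb P(Y>r/10)\le\exp\Big(\frac{o(r)-r/10}{k\Delta_2(J)}\Big)=n^{-\omega(1)}.$$
By a union bound over $b$ and $i$, with positive probability the procedure never stops. ∎

## 6. Proof of Theorem 1

Let $\tau_r$ be the first time at which the minimum degree is at least $r$. It suffices to show that whp, for all $1\le r\le N$, the hypergraph $H_{\tau_r}$ has $r$ edge-disjoint perfect matchings.

Let $\gamma_0$ be given by Proposition 5 for $c=1/(4k)$. Define $d(r)$ by
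$$d(r)-c_0\sqrt{d(r)\log n}=r.$$

### 6.1 The range $r\le\log^{1+\gamma_0}n$

We show that each such $r$ fails with probability $O(\log^{-10}n)$. Put
$$d=\max(d(r),0.6\log n),\qquad s=\sqrt{d\log n},\qquad H^+=H_{\log^3n}.$$
Then $r\le d-c_0s$. With probability $1-n^{-\Omega(1)}$ we have $d<\tau_r\le\log^3n$. The lower bound follows from Lemma 2(a), or, when $d=0.6\log n$, from the usual second moment bound for isolated vertices.

Let $B$ and $B^+$ be the sets of vertices whose degree in $H_d$ is below $d-c_0s/2$ and $d-c_0s/4$, respectively. By Chernoff and (2), w.o.p. $|B^+|\le n^{1-\Omega(1)}$.

Call two distinct vertices *close* if they lie in one edge, or in two intersecting edges, of $H^+$. For a large constant $L$, the following hold with probability $1-n^{-\Omega(1)}$.

* (S1) Each vertex is close to fewer than $L$ vertices of $B^+$.
* (S2) No two vertices of $H_d$-degree at most $6(k+1)L$ are close.
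* (S3) For all $x\ne v$, there are at most six edges $e\ni x$ of $H^+$ such that $e\setminus\{x\}$ meets an edge of $H^+$ through $v$.

To prove these, note that the expected number of connected subgraphs of $H^+$ with boundedly many edges is $n^{1+o(1)}$. Fix such a subgraph witnessing closeness, and ignore its edges when counting degrees. By (1), $L$ specified vertices all have degree below $d-c_0s/4$ with probability $n^{-\Omega(L)}$. This gives (S1). For (S2), ignore also the edges containing both vertices. Their degrees are then independent, and each is at most $6(k+1)L$ with probability at most $n^{-0.6+o(1)}$.

For (S3), the number of edges containing both $x$ and $v$ has mean $n^{-1+o(1)}$. Given the edges at $v$, which w.o.p. number $n^{o(1)}$, the number of other relevant edges is binomial with mean at most $n^{-1+o(1)}$. Each count exceeds three with probability at most $n^{-4+o(1)}$.

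Call an edge $e\ni x$ of $H^+$ *crowded at $x$* if $e\setminus\{x\}$ meets an edge of $H^+$ through a vertex of $B^+\setminus\{x\}$. By (S1) and (S3), at most $6L$ edges are crowded at any vertex.

*Covering $B$.* Let $d^*$ be the first time, not before $d$, at which all vertices of $B$ have degree at least $r$. Then $d^*\le\tau_r$. Let $J$ consist of the edges of $H_{d^*}$ that meet $B$, and let $J_0$ consist of those crowded at some vertex of $B$. An edge of $J_0$ is crowded at each of its vertices, so $\Delta(J_0)\le6L$. An edge of $J\setminus J_0$ contains a single vertex $b\in B$, and every edge of $J$ meeting it contains $b$.

If $r\ge6kL$, greedily colour $J_0$ properly with $r$ colours. If $r<6kL$, consider instead the vertices of $B$ lying in fewer than $r$ edges of $J\setminus J_0$. By (S2) no two are close, so we can properly colour $r$ edges at each of them.

In both cases, give each $b\in B$ its missing colours on uncoloured edges of $J\setminus J_0$. This yields edge-disjoint matchings $M_1,\dots,M_r\subseteq J$, each covering $B$. Among all such families, choose one by a fixed rule depending only on $(B,J)$.

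*Covering the rest.* Condition on $B$ and on the labels of all $k$-sets meeting $B$. This determines the targets $V_i=[n]\setminus V(M_i)$. On $V=[n]\setminus B$, the hypergraph $H_d[V]$ is binomial, conditioned only on every $v\in V$ having degree at least
$$t_v=d-c_0s/2-|\{e\in H_d:v\in e,\ e\cap B\ne\varnothing\}|.$$
Each of these events has probability at least $1/2$ in the binomial model. So Proposition 5 applies with $\Gamma$ complete, $D=d$ and $c=1/(4k)$. Since $d=O(\log^{1+\gamma_0}n)$, we have $\ell=o(\log n)=o(s)$.

It remains to check that $H_d[V]$ is tame outside an event of probability $O(d^{-10})$. Vertices outside $B^+$ are safe, giving (T2). Each $x\in V_i$ lies in at least $r+c_0s/2-6L$ edges of $H_d$ that are not crowded at $x$, and these give (T3).

For (T1), codegrees are at most six by (S3), and $\Delta(H_d)=O(d)$ with probability $1-O(1/n)$. Deleting $B$ changes the other degrees by at most $6L$. The expected number of vertices whose $H_d$-degree differs from $d$ by more than $\beta d/2$ is at most $2ne^{-\beta^2d/12}$. So with probability $1-O(d^{-10})$ there are at most $\beta^2n$ of them, and (T1) follows.

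The packing from Proposition 5 completes $M_1,\dots,M_r$ to perfect matchings of $H_{\tau_r}$.

### 6.2 The range $\log^{1+\gamma_0}n<r\le(1-\frac1{20k})N$

We show that each such $r$ fails with probability $O(r^{-4})$. Put $d=d(r)\sim r$ and $s=\sqrt{d\log n}=o(d)$.

Choose $C_1=C_1(k)\ge1$ so that, at any given time $d'\le\min(2d,N)$, all degrees are $d'\pm C_1s$ with probability at least $1-n^{-10k}$. Put
$$C_2=(2k+2)C_1,\quad C_3=4KC_2,\quad \nu=\frac{c_0}{6C_3},\quad T=\Big\lceil\frac d{C_3s}\Big\rceil,\quad D=\frac dT.$$
Then $D\sim C_3s$ and $3\nu D\le c_0s/2$. Let $R_t=H_{tD}\setminus H_{(t-1)D}$, and fix a partition of $[n]$ into $k+1$ nearly equal parts $P_a$. Let $B$ be the set of vertices whose degree in $H_{d-2D}$ differs from $d-2D$ by more than $c_0s/(10k)$.

For a small constant $c=c(k)>0$, the following hold with probability $1-O(n^{-9k})$, by Chernoff, (2), and Lemmas 2 and 3.

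1. We have $d<\tau_r\le d+C_1s$, and all degrees of each $H_{tD}$ are $tD\pm C_1s$.
2. The complement of $H_d$ is $\lceil\log^2D\rceil$-flexible.
3. In the complement of each $H_{tD}$, every $(k-1)$-set has $(1-tD/N)|P_a|\pm n^{2/3}$ neighbours in each $P_a$.
4. All degrees of each $R_t$ are $D\pm o(s)$, and $|B|\le n^{1-2kc}$.
5. In $R^+=H_{d+C_1s}\setminus H_{d-2D}$, each vertex $v$ lies in at most $D^{1-c}/2$ edges meeting $B\setminus\{v\}$.
6. Each $R_t$, and $R^+$, has $\Delta_2\le D^{1-c}/\log n$.

For item 2, either $d/N\le n^{-1/2}$ or $\log D=\Omega(\log n)$, and Lemma 3 applies in both cases. For item 5, condition on $H_{d-2D}$. This fixes $B$ and leaves the edges of $R^+$ independent, with probabilities $O(D/N)$.

*Rounds $1,\dots,T-1$.* We arrange that after round $t$ there are $\lfloor tD-C_2s\rfloor$ disjoint perfect matchings in $H_{tD}$, and that the unused edges form a subgraph $G_t$ of $R_t$. Item 1 then gives
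$$\delta(G_t)\ge(C_2-C_1)s,\qquad\Delta(G_t)-\delta(G_t)\le2C_1s,\qquad\Delta(G_t)\le2C_2s.$$
In round $t$, condition on the process up to time $(t-1)D$. Apply Lemma 6 with $\Gamma$ the complement of $H_{(t-1)D}$, $\rho=1-(t-1)D/N$, $R=R_t$, $G=G_{t-1}$, and all targets equal to $[n]$. Here $G_0=\varnothing$.

Round 1 needs $\lfloor D-C_2s\rfloor$ matchings, which satisfies (9). Later rounds need $D\pm1$ matchings, while the right side of (9) is at least $D+C_1s-c_0s/2$. The lemma uses all of $G_{t-1}$, so indeed $G_t\subseteq R_t$.

*The last round.* We still need
$$r'=r-\lfloor d-D-C_2s\rfloor=D+(C_2-c_0)s+O(1)$$
matchings. Let $d^*\le\tau_r$ be the first time, not before $d$, at which all vertices of $B$ have degree at least $r$. Let $J\subseteq R^+$ consist of the unused edges of $H_{d^*}$ meeting $B$. Every vertex of $B$ has $J$-degree at least $r'$. Lemma 7 gives disjoint matchings $M_1,\dots,M_{r'}\subseteq J$, each covering $B$.

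All of this is determined by the process up to time $d-D$ and the labels of the $k$-sets meeting $B$. Condition on these data. The distribution of $R_T$ on $V=[n]\setminus B$ is still as in Lemma 6, with degree parameter $D'=D\binom{|V|-1}{k-1}/N=D-o(s)$.

Apply the lemma on $V$ with $G=G_{T-1}[V]$ and targets $[n]\setminus V(M_i)$. Items 3–6 give its hypotheses on $\Gamma$, on codegrees and on the targets. All degrees of $G$ are $C_2s\pm(\frac{c_0}{10k}+o(1))s$. So the right side of (9) is at least
$$D+C_2s-\Big(\frac{2k+1}{10k}+\frac12+o(1)\Big)c_0s>r'.$$
This completes the last $r'$ perfect matchings inside $H_{\tau_r}$.

Since $T\le D$ and $D\ge\sqrt r$, the total failure probability is $O(TD^{-10}+n^{-9k})=O(r^{-4})$.

### 6.3 The range $r>(1-\frac1{20k})N$

Here we find a regular spanning subgraph and apply Theorem B. Put $d_0=(1-\frac1{10k})N$, and let $F$ be the complement of $H_{d_0}$. Whp $\tau_r>d_0$ throughout this range, and the following hold.

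* (D1) Every $(k-1)$-set lies in at most $n/10$ edges of $F$.
* (D2) For every vertex $v$ and all vertex sets $U_1,\dots,U_{k-1}$, at most $\frac1{10k}\prod|U_l|+n^{k-5/4}$ tuples in $\prod U_l$ form an edge of $F$ with $v$.
* (D3) For every $H\supseteq H_{d_0}$ in the process, the numbers $a_v=d_H(v)-\delta(H)$ and $a=\max_va_v$ satisfy $a\le\sqrt N\log^2n$ and $\sum_va_v\ge an/\log^2n$.

The first two follow from Hoeffding's inequality and union bounds. For (D3), let $\bar d$ be the average degree of the complement of $H$. If $\bar d\le1/2$, then $a\le n$, and at least half the vertices are isolated in the complement and have $a_v=a$.

For each possible $\bar d\in(\frac12,N/2]$, w.o.p. all degrees of $H_{\bar d}$ are $\bar d\pm\frac12\sqrt{\bar d}\log^2n$, and some degree is at least $\bar d+\sqrt{\bar d}$ by Lemma 2(b). Conditioning on the number of edges costs only a polynomial factor. So whp the same holds for all the relevant complements in the process, which proves (D3).

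Fix such an $H$. We find $A\subseteq H$ with degrees $a_v$ in which every $(k-1)$-set lies in at most $n/5$ edges. We may assume $a>0$.

Take $a_v$ copies of each vertex $v$. Their total number is divisible by $k$ and is at least $ka$. Dealing them out cyclically therefore partitions them into *rows* of $k$ distinct vertices. Choose such a partition together with a largest possible set of *accepted* rows, subject to two conditions: the accepted rows are distinct edges of $H$, and each $(k-1)$-set lies in at most $n/5$ of them.

Suppose a row $(v_1,\dots,v_k)$ is not accepted. Choose $k-1$ rows independently and uniformly, order each at random, and write them below it to form a $k\times k$ array. Column $l$ consists of $v_l$ and $k-1$ independent vertices, each taking any given value with probability at most $\lambda=\log^2n/n$. With probability $1-o(1)$, all $k^2$ entries are distinct.

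By multilinearity, (D2) extends from sets to weights in $[0,1]$. So a given column lies in $F$ with probability at most $\frac1{10k}+o(1)$. At most $a$ rows contain $v_l$. There are $O(a)$ sets of size $k-1$ lying in more than $n/5-1$ accepted rows, and $O(a/n)$ of them contain $v_l$. Thus column $l$ equals an existing row, or contains such a set, with probability $O(a\lambda^{k-1})=o(1)$.

With positive probability we can therefore replace the $k$ rows by the $k$ columns and accept them all. This contradicts maximality. Hence every row is accepted, and the rows form $A$.

Now $H\setminus A$ is $\delta(H)$-regular, and by (D1) every $(k-1)$-set lies in at least $0.6n$ of its edges. Theorem B decomposes it into $\delta(H)$ perfect matchings.

The failure probabilities in the three ranges sum to $o(1)$, which proves Theorem 1. ∎
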